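\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\g{\gamma}
\def\la{\langle}
\def\ra{\rangle}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\on}{\text{ on }}
\begin{document}

\title{Exact asymptotics for gaps in the real roots of random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a polynomial of degree $n$ with i.i.d.\ coefficients of mean $0$ and variance $1$. We prove that it has no real root within $M/n$ of $1$ with probability $(\kappa+o(1))M^{-3/8}$, and none within $M/n$ of the unit circle with probability $(\kappa^2+o(1))M^{-3/4}$. The constant $\kappa$ is universal, and the estimates hold whenever $M\to\infty$ and $M=o(n)$. We also treat macroscopic windows. In particular, for even $n$ the probability of having no real root is $(c+o(1))n^{-3/4}$ with $0<c<\infty$. This replaces the factor $n^{o(1)}$ in theorems of Dembo--Poonen--Shao--Zeitouni and Ghosal--Mukherjee by a constant.
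\end{abstract}

\maketitle

\section{Introduction}

This paper concerns long gaps in the set $R_n=\{x\in\R:f_n(x)=0\}$, where
\[
f_n(x)=\sum_{k=0}^n\xi_kx^k
\]
and the $\xi_k$ are independent copies of a real random variable $\xi$ with $\E\xi=0$ and $\E\xi^2=1$.

By work of Kac \cite{Kac} and Ibragimov and Maslova \cite{IM}, $f_n$ has about $\frac2\pi\log n$ real roots, most of them close to $\pm1$. Shepp and Vanderbei \cite{SV} conjectured that the closest one lies within $O(1/n)$ of the unit circle. Michelen \cite{Mic} proved this. He showed that $n^{-1/2}f_n(1+t/n)$ converges in law, uniformly on compact sets, to the centered Gaussian process $g$ with
\[
\E g(t)g(t')=\int_0^1e^{(t+t')u}\,du,
\]
that the rescaled real roots converge as well, and that for every $\delta>0$ some window $[1-M/n,1+M/n]$ contains a root with probability at least $1-\delta$ when $n$ is large. That theorem gives no rate in $M$, and $M$ may not grow with $n$. Related work treats the closest complex roots \cite{MS,CNYZ}, hole radii at other points \cite{NN}, and local correlations \cite{MY}.

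The largest possible gap has a separate history. Dembo, Poonen, Shao and Zeitouni \cite{DPSZ} proved that $\P(R_n=\emptyset)=n^{-b+o(1)}$ for even $n$ if $\xi$ has all moments, with $b$ universal. The value $b=3/4$ was found by Poplavskyi and Schehr \cite{PS} and by FitzGerald, Tribe and Zaboronski \cite{FTZ}. Ghosal and Mukherjee \cite{GM} showed that finite variance suffices for the estimate $n^{-3/4+o(1)}$. For the infinite Gaussian power series, whose real zeros form a Pfaffian process \cite{MatS}, the gap probability is known together with its constant \cite{FTZ}. For polynomials, the results just listed identify only the exponent.

We obtain the gap probability up to a factor $1+o(1)$, in both mesoscopic and macroscopic windows, under the hypotheses of \cite{Mic}.

\begin{theorem}\label{th:main}
The limit $\kappa=\lim_{M\to\infty}M^{3/8}\,\P(g\text{ has no zero in }[-M,M])$ exists and lies in $(0,\infty)$. Suppose that $\E\xi=0$ and $\E\xi^2=1$.
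\begin{enumerate}[(a)]
\item If $M\to\infty$ and $M/n\to0$, then
\begin{align*}
\P\big(R_n\cap[1-M/n,1+M/n]=\emptyset\big)&\sim\kappa M^{-3/8},\\
\P\big(\,\big||r|-1\big|>M/n\text{ for all }r\in R_n\big)&\sim\kappa^2M^{-3/4}.
\end{align*}
\item Let $I\subset[0,\infty)$ be a fixed interval with $1$ in its interior. There are $c_1,c_2\in(0,\infty)$, depending on $I$ and the law of $\xi$, such that
\begin{align*}
\P(R_n\cap I=\emptyset)&\sim c_1n^{-3/8},\\
\P\big(R_n\cap(I\cup-I)=\emptyset\big)&\sim c_2n^{-3/4}\qquad(n\text{ even}).
\end{align*}
In particular $n^{3/4}\,\P(f_n\text{ has no real root})$ has a finite positive limit along even $n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:all}
We have $\P(R_n\cap[1-M/n,1+M/n]=\emptyset)=\Theta(M^{-3/8})$ uniformly for $1\le M\le n$, with constants depending only on the law of $\xi$.
\end{corollary}

The optimal $M$ in Michelen's theorem is therefore $(1+o(1))(\kappa/\delta)^{8/3}$ as $\delta\to0$. The range in (a) cannot be enlarged: for Gaussian coefficients and $M=tn$ with $0<t\le1$, Lemma \ref{lem:gauss} gives the constant $\kappa(1-t^2/4)^{3/16}$ in place of $\kappa$. We do not obtain closed forms for $\kappa$, $c_1$ or $c_2$.

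Here is the reason that two moments are enough. Avoiding roots costs a factor $2^{-3/16}$ for each dyadic scale on each side of each of $\pm1$. We will see that a coefficient of size $t\sqrt k$ at distance $k$ from an end of the polynomial gains at most a factor $O(t^{3/2})$ for $t\geq 1$. Since $3/2<2$, these gains have a finite total expectation.

\subsection{Overview and Organization}

A Gaussian polynomial is positive on a given set exactly when its coefficients lie in a certain convex increasing set. In Section \ref{sec:conditioned} we use this to prove an approximate Markov property: for two intervals with a long overlap, the probabilities of positivity satisfy $P(W_1\cup W_2)P(W_1\cap W_2)\approx P(W_1)P(W_2)$. The proof cuts and pastes triangular transport maps. In Section \ref{sec:gauss} we use this property to join the power series asymptotics of \cite{FTZ} to the scaling limit of \cite{Mic}.

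Section \ref{sec:replace} replaces all but boundedly many coefficients by Gaussians. We measure errors relative to the Gaussian probability, in a weighted norm that allows all shifts of the polynomial, and show that they are summable over scales. Section \ref{sec:proof} takes limits and shows that the constants are positive.

Several ideas are borrowed. Decompositions of the coefficients by scale appear in \cite{DPSZ,GM}, and strong approximation is used in \cite{DPSZ}. Gaussian shifts and log-concavity were used to move the boundary in persistence problems in \cite{AD} and \cite{FFM}. The entropy calculation for triangular maps follows Talagrand's proof of his transport inequality \cite{Tal}. Comparing with Gaussians of truncated variance is a classical device; see Major \cite{Maj}.

\subsection{Notation}

We write $C,c$ for positive constants that may change between occurrences. Assume $n\ge8$ and define $L$ by $2^{L+2}\le n<2^{L+3}$. For $0\le j<L$ define \emph{blocks} and \emph{cells} by
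\begin{align*}
B_j&=\{k:2^j\le k+1<2^{j+1}\},& Q_j&=[1-2^{-j},1-2^{-j-1}),\\
B_{2L-j}&=\{n-k:k\in B_j\},& Q_{2L-j}&=\{x>0:1/x\in Q_j\}.
\end{align*}
Let $B_L$ and $Q_L$ be what remains of $\{0,\dots,n\}$ and $[0,\infty)$. With $N_j=2^{\min(j,2L-j)}$ we have $N_j\le|B_j|\le8N_j$. The reversal $f(x)\mapsto x^nf(1/x)$ exchanges $j$ and $2L-j$. For $x\in Q_i$ put
\[
\nu(x)=\sqrt{N_i}\max(1,x)^n,\qquad e_j(x)=2^{-|i-j|/2}\nu(x).
\]
If $q$ lies between $i$ and $j$, endpoints included, then
\begin{equation}\label{eq:between}
e_j=2^{-|j-q|/2}e_q\quad\on Q_i.
\end{equation}
Let $E_j(x)=\sqrt{N_j}\,(x^{\min B_j}+x^{\max B_j})$. For a sequence $a=(a_k)$ write
\[
|a|_j=\Big(\sum_{k\in B_j}|a_k|^2\Big)^{1/2},\qquad Z_j(a)=N_j^{-1/2}\max_J\Big|\sum_{k\in J}a_k\Big|,
\]
where $J$ runs over subintervals of $B_j$. Then $Z_j(a)\le C|a|_j$. If the $a_k$ are independent and centered, Doob's inequality gives $\E Z_j(a)^2\le C\max_{k\in B_j}\E|a_k|^2$.

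\section{Gaussian polynomials conditioned to be positive}\label{sec:conditioned}

We begin by checking that the block $B_j$ acts mainly on the cell $Q_j$.

\begin{lemma}\label{lem:scales}
For $k\in B_j$ and $x\in Q_j$ we have $\sqrt{N_j}\,x^k\ge c\nu(x)$. For every subinterval $J\subset B_j$ and every $x\ge0$,
\[
\Big|\sum_{k\in J}a_kx^k\Big|\le Z_j(a)E_j(x)\qquad\text{and}\qquad E_j(x)\le Ce_j(x).
\]
\end{lemma}
\begin{proof}
By reversal assume $x\le1$. The first claim is trivial for $j=0$, and otherwise follows from $(1-2^{-j})^{8\cdot2^j}\ge c$. The second is summation by parts. For the third let $x\in Q_i$. If $j\le i$, use $E_j\le2\sqrt{N_j}$. If $j>i$, put $m=\min(j,L)$. Then $x^k\le C\exp(-2^{m-i-1})\le C2^{i-m}$ for $k\in B_j$, and $\sqrt{N_j}\,2^{i-m}=e_j(x)$.
\end{proof}

Fix $\Lambda\ge1$; constants in this section depend only on $\Lambda$. Let $s_0,\dots,s_n\in[\Lambda^{-1},\Lambda]$, let $\g$ be a standard Gaussian vector in $\R^{n+1}$, and put
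\[
G_z(x)=\sum_{k=0}^ns_kz_kx^k\quad(z\in\R^{n+1}),\qquad G=G_\g.
\]
A \emph{boundary} is a function $\psi:[0,\infty)\to(-\infty,\infty]$ with $\psi\ge-\Lambda\nu$. Set
\[
A(\psi)=\{z:G_z+\psi>0\on[0,\infty)\},\qquad P(\psi)=\P(\g\in A(\psi)).
\]
To impose positivity only on a set $W$, we take $\psi=\infty$ off $W$. The sets $A(\psi)$ are convex and increasing. By Harris's inequality, increasing events in $\g$ are positively correlated.

By Lemma \ref{lem:scales} we may fix vectors $h_i=CN_i^{-1/2}\one_{B_i}$ with
\[
|h_i|\le C,\qquad0\le G_{h_i}\le Ce_i,\qquad G_{h_i}\ge\nu\on Q_i.
\]
The same lemma gives $\E\sup_{Q_i}|G|/\nu\le C$, so $G\ge-C\nu$ on $Q_i$ with probability at least $1/2$. Shift by a constant multiple of $h_i$ and use $\P(\g+h\in A)^2\le e^{|h|^2}\P(\g\in A)$. This gives
\begin{equation}\label{eq:cell}
\P(G>\Lambda\nu\on Q_i)\ge c.
\end{equation}
In particular $P(\psi)>0$ for every boundary. The next lemma controls the effect of moving the boundary, however small $P(\psi)$ is.

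\begin{lemma}\label{lem:lip}
Let $\psi$ be a boundary and let $t_i\ge0$. If $\psi'\le\psi+t_i\nu$ on $Q_i$ for each $i$, then $P(\psi')\le P(\psi)\exp(C\sum_it_i)$.
\end{lemma}
\begin{proof}
Let $A=A(\psi)$ and $m=\E[\g\mid\g\in A]$. The function
\[
\mathcal L(h)=\log\frac{\P(\g+h\in A)}{\P(\g\in A)}=\log\E\big[e^{\la h,\g\ra-|h|^2/2}\mid\g\in A\big]
\]
is concave, since marginals of log-concave functions are log-concave \cite{Pre}. Its gradient at $0$ is $m$. Together with Jensen's inequality this gives
\[
\la m,h\ra-|h|^2/2\le\mathcal L(h)\le\la m,h\ra.
\]
Let $m_*=\max_i\la m,h_i\ra\ge0$, attained at $i=j$. Taking $h=\sum t_ih_i$ shows
\begin{equation}\label{eq:mstar}
P(\psi')\le P(\psi)\exp\Big(m_*\sum_it_i\Big),
\end{equation}
so it remains to bound $m_*$.

For $t\ge1$ let $H$ be the union of the cells $Q_i$ with $|i-j|\le2\log_2t$. Harris's inequality and \eqref{eq:mstar} give
\[
P(\psi+tG_{h_j})\,\P(G>\Lambda\nu\on H)\le P(\psi+Cte_j\one_{H^c})\le P(\psi)e^{C_1m_*},
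\]
where $C_1$ does not depend on $t$. By \eqref{eq:cell} and the lower bound on $\mathcal L$, the left side is at least $P(\psi)e^{tm_*-Ct^2}c^{\,4\log_2t+1}$. The choice $t=C_1+1$ yields $m_*\le C$.
\end{proof}

We next give a variational description of $F(\psi)=-\log P(\psi)$. Call a map $S:\R^{n+1}\to\R^{n+1}$ \emph{triangular} if each $S_k$ depends only on $z_0,\dots,z_k$, is $C^1$ in $z_k$ with $\partial_kS_k>0$, and satisfies $S_k(\g)\in L^2$ and $\log\partial_kS_k(\g)\in L^1$. Taking a separate convex combination in each coordinate preserves this class. We abbreviate $S(\g)$ to $S$ and define
\[
c_k(S)=\E\big[\tfrac12S_k^2-\tfrac12-\log\partial_kS_k\big],\qquad\mathcal C(S)=\sum_kc_k(S).
\]
For measurable $U\ge0$, changing variables one coordinate at a time gives
\[
\E e^{-U(\g)}\ge\E\Big[e^{-U(S)-|S|^2/2+|\g|^2/2}\prod_k\partial_kS_k\Big].
\]
Hence, by Jensen's inequality,
\begin{equation}\label{eq:gibbs}
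-\log\E e^{-U(\g)}\le\mathcal C(S)+\E U(S).
\end{equation}
Taking $U=0$ and a map that changes only one coordinate shows $c_k\ge0$. Concavity of the logarithm gives
\begin{equation}\label{eq:convex}
2c_k\Big(\frac{S+S'}2\Big)\le c_k(S)+c_k(S')-\tfrac14\E(S_k-S'_k)^2.
\end{equation}
With $S'$ the identity, this shows $c_k(S)\ge\frac14\E(S_k-\g_k)^2$.

Let $T^\psi$ be the Knothe map from the law of $\g$ to its law conditioned on the interior of $A(\psi)$. Thus $T^\psi_k$ is the increasing function of $z_k$ that carries the standard Gaussian to the conditional law of the $k$th coordinate, given that the earlier ones equal $T^\psi_0,\dots,T^\psi_{k-1}$. The conditional densities are log-concave, so they are positive and continuous on open intervals. The marginals are log-concave, so their log-densities are integrable. It follows that $T^\psi$ is triangular. The change of variables formula reads $\prod_k\partial_kT^\psi_k=P(\psi)e^{|T^\psi|^2/2-|\g|^2/2}$, so
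\[
T^\psi\in A(\psi)\text{ almost surely},\qquad\mathcal C(T^\psi)=F(\psi).
\]

\begin{lemma}\label{lem:soft}
Let $\psi$ be a boundary.
\begin{enumerate}[(i)]
\item Let $S$ be triangular and fix $q,q'\in\{0,\dots,2L\}$. If $\eta\ge0$ is a random variable and $G_S+\psi>-\eta(e_q+e_{q'})$ almost surely, then
\[
F(\psi)\le\mathcal C(S)+C\big(\E\eta+\sqrt{\E\eta}\big).
\]
\item For every $j$ we have $\E|T^\psi-\g|_j^2\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U(z)=\inf\{t\ge0:z\in A(\psi+t(e_q+e_{q'}))\}$. Lemma \ref{lem:lip} gives $\P(U(\g)<t)\le P(\psi)e^{C_1t}$. For $\lambda\ge2C_1$ we get
\[
\E e^{-\lambda U(\g)}\le\frac{\lambda}{\lambda-C_1}P(\psi)\le e^{2C_1/\lambda}P(\psi).
\]
Since $U(S)\le\eta$, \eqref{eq:gibbs} gives $F(\psi)\le\mathcal C(S)+\lambda\E\eta+2C_1/\lambda$. Optimizing in $\lambda$ proves (i).

For (ii), let $V=T^\psi-\g$. Let $S_k$ be the identity for $k\in B_j$ and equal to $T^\psi_k$ otherwise. By Lemma \ref{lem:scales}, (i) applies with $q=q'=j$ and $\eta=C|V|_j$. Therefore
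\[
F(\psi)\le F(\psi)-\tfrac14\E|V|_j^2+C(1+\E|V|_j),
\]
which proves (ii).
\end{proof}

We can now exchange the right halves of two boundaries.

\begin{lemma}\label{lem:splice}
Suppose that the boundaries $\psi,\psi'$ agree on $\ell\geq1$ consecutive cells. Let $\psi_1$ equal $\psi$ on and to the left of these cells, and $\psi'$ to their right. Define $\psi_2$ in the same way with $\psi,\psi'$ exchanged. Then
\[
|F(\psi_1)+F(\psi_2)-F(\psi)-F(\psi')|\le C\ell^{-1/4}.
\]
\end{lemma}
\begin{proof}
Let the common cells have indices in $[q_1,q_2]$. Write $T=T^\psi$, $T'=T^{\psi'}$, $D=T'-T$ and $\eta_q=\sum_j2^{-|j-q|/2}|D|_j$. Lemma \ref{lem:soft}(ii) gives $\E|D|_j^2\le C$ and $\E\eta_q\le C$.

For $\chi\in[0,1]^{2L+1}$ let $S^\chi$ be the triangular map equal to $T+\chi_jD$ on $B_j$. Suppose that whenever $\chi_i\ne\chi_j$, some element of a set $\mathcal Q$ lies between $i$ and $j$. Lemma \ref{lem:scales} and \eqref{eq:between} show that on $Q_i$
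\begin{equation}\label{eq:paste}
\big|G_{S^\chi}-(1-\chi_i)G_T-\chi_iG_{T'}\big|\le C\sum_{j:\chi_j\ne\chi_i}|D|_je_j\le C\sum_{q\in\mathcal Q}\eta_qe_q.
\end{equation}

First take $\chi=1/2$ on $[q_1,q_2]$ and $\mathcal Q=\{q_1,q_2\}$. If $\chi=0$ elsewhere, then \eqref{eq:paste} and Lemma \ref{lem:soft}(i) give $F(\psi)\le\mathcal C(S^\chi)+C$. If $\chi=1$ elsewhere, they give $F(\psi')\le\mathcal C(S^\chi)+C$. Adding these and using \eqref{eq:convex}, we obtain
\[
\sum_{j=q_1}^{q_2}\E|D|_j^2\le C.
\]
By Cauchy--Schwarz, $\sum_{q=q_1}^{q_2}\E\eta_q\le C\sqrt\ell$; the blocks outside $[q_1,q_2]$ contribute $O(1)$ to this sum. So some $q\in[q_1,q_2]$ has $\E\eta_q\le C\ell^{-1/2}$.

Now take $\chi_j=\one\{j>q\}$ and $\mathcal Q=\{q\}$. Then $\mathcal C(S^\chi)+\mathcal C(S^{1-\chi})=F(\psi)+F(\psi')$. Apply Lemma \ref{lem:soft}(i) to $(\psi_1,S^\chi)$ and to $(\psi_2,S^{1-\chi})$. This gives
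\[
F(\psi_1)+F(\psi_2)\le F(\psi)+F(\psi')+C\ell^{-1/4}.
\]
The same argument starting from $\psi_1,\psi_2$ gives the reverse inequality.
\end{proof}

Write $P(W)=\P(G+\psi>0\on W)$ for a fixed boundary $\psi$. If $W_1,W_2$ are intervals whose intersection contains $\ell$ cells, Lemma \ref{lem:splice} gives
\begin{equation}\label{eq:markov}
P(W_1\cup W_2)=\frac{P(W_1)P(W_2)}{P(W_1\cap W_2)}\exp\big(O(\ell^{-1/4})\big).
\end{equation}

\section{Asymptotics for Gaussian coefficients}\label{sec:gauss}

For an interval $W\subset[0,\infty)$ let $p_{n,s}(W)=\P(G>0\on W)$. We write $p_n(W)$ when all $s_k=1$.

Let $\Gamma(x)=\sum_{k\ge0}\g_kx^k$ be the standard Gaussian power series and let $\tau(x)=\log\frac{1+x}{1-x}$. The correlation of $\Gamma(x)$ and $\Gamma(y)$ is $\operatorname{sech}((\tau(x)-\tau(y))/2)$, so the sign of $\Gamma$ is stationary in $\tau$. FitzGerald, Tribe and Zaboronski \cite{FTZ} proved that the probability that $\Gamma$ has no zero in $[-1+2\eps,1-2\eps]$ is asymptotic to a positive constant times $\eps^{3/8}$ as $\eps\to0$. Equivalently, for some $c_*>0$,
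\begin{equation}\label{eq:FTZ}
\P(\Gamma>0\on[x,y])\sim c_*e^{-\frac3{16}(\tau(y)-\tau(x))}\qquad\text{as }\tau(y)-\tau(x)\to\infty.
\end{equation}
We transfer this to polynomials.

\begin{lemma}\label{lem:gauss}
If $W$ is a union of $\ell$ consecutive cells, then $p_n(W)\ge c2^{-3\ell/16}$. The limit $\kappa$ exists in $(0,\infty)$. If $W$ has endpoints $0\le x<1<y\le\infty$ with $n(1-x)\to\infty$ and $n(y-1)\to\infty$, then
\[
p_n(W)\sim\frac\kappa2\big(4n^2e^{-\tau(x)-\tau(1/y)}\big)^{-3/16}.
\]
\end{lemma}
\begin{proof}
Let $r\ge1$ and let $W'\subset Q_0\cup\dots\cup Q_{L-r}$ be an interval. We have $\Gamma(x)-G(x)=x^{n+1}\widetilde\Gamma(x)$, where $\widetilde\Gamma$ is a copy of $\Gamma$ independent of $G$. Summation by parts gives $\E\sup_{Q_i}|\widetilde\Gamma|\le C2^{i/2}$ for $i<L$. Hence
\[
Y=\sum_{i\le L-r}\sup_{Q_i}\frac{|\Gamma-G|}\nu\quad\text{satisfies}\quad\E Y\le C\sum_{i\le L-r}e^{-2^{L-i}}\le C2^{-r}.
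\]
As $Y$ is a seminorm of a Gaussian sequence, Gaussian concentration gives $\E e^{CY}\le\exp(O(2^{-r}))$. Conditioning on $\widetilde\Gamma$ and using Lemma \ref{lem:lip} in both directions, we find
\begin{equation}\label{eq:series}
\E[e^{-CY};Y\le1]\le\frac{\P(\Gamma>0\on W')}{p_n(W')}\le\E e^{CY}.
\end{equation}
The ratio is thus bounded above, and it tends to $1$ uniformly as $r\to\infty$.

For the first claim, split $W$ into its parts to the left of, inside, and to the right of $Q_L$. Bound these using \eqref{eq:FTZ}, \eqref{eq:series}, \eqref{eq:cell} and reversal, and apply Harris's inequality.

For the remaining claims, fix a large $R$ and let $n$ be large. Whether $W$ contains its endpoints does not affect $p_n(W)$. Put
\[
W_1=[x,1-R/n],\qquad O=[1-R^2/n,1-R/n],\qquad W_2=[1/y,1-R/n],
\]
and $W_0=[1-R^2/n,(1-R^2/n)^{-1}]$. Two applications of \eqref{eq:markov}, together with reversal, give
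\[
p_n(W)=(1+o_{R\to\infty}(1))\,p_n(W_0)\frac{p_n(W_1)}{p_n(O)}\frac{p_n(W_2)}{p_n(O)}.
\]
By \eqref{eq:FTZ} and \eqref{eq:series}, the first ratio is $(1+o_{R\to\infty}(1))(2ne^{-\tau(x)}/R^2)^{-3/16}$. The second is the same with $1/y$ in place of $x$.

The convergence to $g$ from \cite{Mic} gives $p_n(W_0)\to\P(g>0\on[-R^2,R^2])>0$. Here we use that $g$ is a Gaussian multiple of the positive function $\int_0^1e^{tu}du$ plus an independent process. This shows that its minimum on $[-R^2,R^2]$ is almost surely nonzero and is positive with positive probability. Therefore the upper and lower limits of $p_n(W)(4n^2e^{-\tau(x)-\tau(1/y)})^{3/16}$ both equal
\[
(1+o_{R\to\infty}(1))\,R^{3/4}\,\P(g>0\on[-R^2,R^2]).
\]
One large value of $R$ shows that they are finite and positive. Letting $R\to\infty$ shows that they coincide, that $\kappa$ exists, and that their value is $\kappa/2$.
\end{proof}

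Truncation will produce Gaussian coefficients of unequal variances. Only the total variation of these variances matters. For $k\in B_j$ let $\Delta(k,W)=\min\{|i-j|:Q_i\cap W\ne\emptyset\}$.

\begin{lemma}\label{lem:profile}
For every nonempty interval $W$,
\[
\Big|\log\frac{p_{n,s}(W)}{p_n(W)}\Big|\le C_\Lambda\sum_{k<n}|s_{k+1}-s_k|\,2^{-\Delta(k,W)/2}.
\]
\end{lemma}
\begin{proof}
Pass from the constant sequence $s_0$ to $s$ through the sequences $(s_{\min(i,k)})_i$, $k=0,\dots,n$, and subdivide each step. Since steps can be reversed, it suffices to prove the following. If $s'$ is obtained from $s$ by multiplying the entries after the $k$th by $1+\eta$, with $|\eta|$ small, then
\[
p_{n,s'}(W)\ge e^{-C|\eta|\beta}p_{n,s}(W),\qquad\beta=2^{-\Delta(k,W)/2}.
\]

Let $k\in B_q$ and split $G=G^{\le}+G^{>}$ after the $k$th term. The new polynomial is
\[
G+\eta G^>=(1+\eta)\Big(G-\frac\eta{1+\eta}G^\le\Big).
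\]
Consider the seminorm $Z(z)=\sum_j2^{-|j-q|/2}Z_j((s_iz_i)_i)$. By Lemma \ref{lem:scales} and \eqref{eq:between}, $CZ(\g)e_q$ bounds $|G^>|$ on the cells $Q_i$ with $i\le q$, and bounds $|G^\le|$ on the other cells. So the new polynomial is positive on $W$ if $G>C|\eta|Z(\g)e_q$ on $W$.

Let $h=\beta^{-1}\sum_{i:Q_i\cap W\ne\emptyset}2^{-|i-q|/2}h_i$. Then $\sum_j|h|_j\le C$, $Z(h)\le C$, and $\beta G_h\ge e_q$ on $W$. Put $A=\{z:G_z>0\on W\}$, $\eps=C|\eta|\beta$ and $\Theta(z)=z-\eps Z(z)h$. We have shown that $p_{n,s'}(W)\ge\P(\Theta(\g)\in A)$.

For small $\eps$, the map $\Theta$ is an increasing bijection of each line parallel to $h$, with Lipschitz constant at most $1+C\eps$ on that line. Moreover $\Theta^{-1}(z)=z+th$ with $0\le t\le2\eps Z(z)$. Changing variables,
\[
\frac{\P(\Theta(\g)\in A)}{\P(\g\in A)}\ge\frac1{1+C\eps}\,\E\Big[e^{-2\eps Z(\g)|\la h,\g\ra|-C\eps^2Z(\g)^2}\,\Big|\,\g\in A\Big].
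\]
The conditioned vector has the law of $\g+V$, where $\E|V|_j^2\le C$ for all $j$ by Lemma \ref{lem:soft}(ii). Thus $Z(\g)$ and $\la h,\g\ra$ have bounded conditional second moments. Jensen's inequality finishes the proof.
\end{proof}

We deduce that a large change of boundary gains only a small power.

\begin{lemma}\label{lem:weighted}
There are absolute constants $C,C_0$ with the following property. If $s_k\in[1/2,1]$ and $\sum_k|s_{k+1}-s_k|\le2$, then for all $t_j\ge0$ and all intervals $W$,
\[
\P\Big(G+\sum_jt_je_j>0\on W\Big)\le Cp_n(W)\prod_j(1+C_0t_j)^{3/4}.
\]
\end{lemma}
\begin{proof}
Let $H_j$ be the union of the cells $Q_i$ with $|i-j|\le2\log_2t_j$; it is empty if $t_j<1$. For $t_j\ge1$, Lemmas \ref{lem:gauss} and \ref{lem:profile} give $p_{n,s}(H_j)\ge ct_j^{-3/4}$. By Harris's inequality and Lemma \ref{lem:lip},
\begin{align*}
\P\Big(G+\sum_jt_je_j>0\on W\Big)\prod_{t_j\ge1}p_{n,s}(H_j)
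&\le\P\Big(G+\sum_jt_je_j\one_{H_j^c}>0\on W\Big)\\
&\le p_{n,s}(W)\prod_je^{C\min(t_j,1)}.
\end{align*}
Finally $p_{n,s}(W)\le Cp_n(W)$ by Lemma \ref{lem:profile}. The claim follows for large $C_0$.
\end{proof}

The last Gaussian estimate allows finitely many fixed coefficients at each end. Fix polynomials $u,v$ with zero constant term, a nondecreasing sequence $(\bar s_k)_{k\ge0}$ in $[1/2,1]$, and integers $k_n\to\infty$. Take $s_k=\bar s_{\min(k,n-k,k_n)}$. For $W\subset(0,\infty)$ put
\[
\psi_n(x)=u(1/x)+x^nv(x),\qquad P_n(W)=\P(G+\psi_n>0\on W).
\]

\begin{lemma}\label{lem:ends}
As $\eps\to0$ and $n\to\infty$, we have $P_n(W)/p_n(W)\to1$ uniformly over intervals $W\subset[1-\eps,1+\eps]$. For each fixed interval $I\subset(0,\infty)$ with $1$ in its interior, $n^{3/8}P_n(I)$ has a finite limit.
\end{lemma}
\begin{proof}
On $Q_i\cap W$ we have $|\psi_n|\le CN_i^{-1/2}\nu$, and the cells meeting $W$ have $N_i\ge c\min(n,1/\eps)$. Lemma \ref{lem:lip} gives $P_n(W)/p_{n,s}(W)\to1$. Also $\Delta(k,W)\to\infty$ when $\min(k,n-k)$ is bounded. Since $\bar s$ has bounded variation, Lemma \ref{lem:profile} gives $p_{n,s}(W)/p_n(W)\to1$. This proves the first claim.

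If $\inf I=0$ and $u$ has a negative leading coefficient, then $P_n(I)=0$. The same holds if $\sup I=\infty$ and $v$ has a negative leading coefficient. Otherwise $\psi_n\ge-\Lambda\nu$ on $I$, with $\Lambda$ independent of $n$. For small $\eps$ let $W=[1-\eps,1+\eps]$, $I_1=I\cap(0,1-\eps^2]$ and $I_2=I\cap[1+\eps^2,\infty)$. For large $n$, \eqref{eq:markov} gives
\[
P_n(I)=(1+o_{\eps\to0}(1))\,P_n(W)\frac{P_n(I_1)}{P_n(I_1\cap W)}\frac{P_n(I_2)}{P_n(I_2\cap W)}.
\]
On $I_1$, the function $G+x^nv(x)$ converges uniformly in probability to $\sum_k\bar s_k\g_kx^k$. Conditioning on all variables but $\g_0$ shows that the infimum of this series plus $u(1/x)$, over $I_1$ or over $I_1\cap W$, has a positive density. So $P_n(I_1)$ and $P_n(I_1\cap W)$ have positive limits. By reversal the same is true for $I_2$.

By the first claim and Lemma \ref{lem:gauss}, $n^{3/8}P_n(W)$ is eventually within a factor $1+o_{\eps\to0}(1)$ of a positive number depending only on $\eps$. The upper and lower limits of $n^{3/8}P_n(I)$ are therefore finite and positive, with ratio $1+o_{\eps\to0}(1)$. Let $\eps\to0$.
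\end{proof}

\section{Replacing the coefficients}\label{sec:replace}

From now on constants may depend on the law of $\xi$, but not on $n$ or on the interval $W\subset[0,\infty)$.

We handle positive and negative roots together by using coefficients in $\R^d$, $d\in\{1,2\}$. Fix signs $\omega_1,\omega_2$. Let $\theta_k=\omega_1$ if $d=1$, and $\theta_k=(\omega_1,(-1)^k\omega_2)$ if $d=2$. In the second case
\[
\sum_k\xi_k\theta_kx^k=(\omega_1f_n(x),\omega_2f_n(-x)).
\]
On $\R^d$ we use the maximum norm and the coordinatewise order, and $\one$ is the all-ones vector. Call $k$ \emph{aligned} if $\theta_k=\pm\one$. Of any two consecutive indices, at least one is aligned.

A \emph{model} is a sequence $a=(a_0,\dots,a_n)$ of independent centered vectors in $\R^d$ with $\E|a_k|^2\le2$. For an $\R^d$-valued polynomial $\psi$ of degree at most $n$ define
\begin{align*}
\Phi_a(\psi)&=p_n(W)^{-d}\,\P\Big(\sum_ka_kx^k+\psi(x)>0\on W\Big),\\
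w(\psi)&=\inf\Big\{\prod_j(1+C_0t_j)^{3/2}:t_j\ge0,\ |\psi|\le\sum_jt_je_j\on[0,\infty)\Big\},
\end{align*}
and let $\|\Phi\|=\sup_\psi|\Phi(\psi)|/w(\psi)$. We have $w(0)=1\le w(\psi)$ and $w(\psi+\psi')\le w(\psi)w(\psi')$. In particular $\|\Phi_a\|<\infty$ for each $n$. Write $\Phi_\xi$ for the function attached to the model $(\xi_k\theta_k)$.

Let $\widehat B_j$ be the union of $B_j$ and its neighboring blocks. Let $\widehat Z_j$ and $\widehat E_j$ be the corresponding sums of the $Z_i$ and the $E_i$. If a polynomial $Y$ has coefficients supported in $\widehat B_j$, then Lemma \ref{lem:scales} gives
\begin{equation}\label{eq:local}
|Y|\le\widehat Z_j(Y)\widehat E_j,\qquad w(Y)\le C(1+\widehat Z_j(Y))^{3/2}.
\end{equation}
Suppose $a^\circ$ is obtained from a model $a$ by setting some coefficients in $\widehat B_j$ to zero. The deleted polynomial is at least $-C\widehat E_j\one$ with probability at least $1/2$. So $\Phi_{a^\circ}(\psi)\le2\Phi_a(\psi+C\widehat E_j\one)$, and
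\begin{equation}\label{eq:delete}
\|\Phi_{a^\circ}\|\le C\|\Phi_a\|.
\end{equation}

Our first tool turns a good coupling on one block into a bound in this norm.

\begin{lemma}\label{lem:couple}
Let $0<j<2L$ and $N=N_j$. Let $a,a'$ be models with the same laws outside $B_j$. Assume that
\begin{enumerate}[(i)]
\item $\P(a_k\ge c_0\one)\ge c_0$ and $\P(a_k\le0)\ge c_0$ for all aligned $k\in B_{j-1}\cup B_{j+1}$, where $c_0>0$;
\item there is a coupling with $\E Z_j(a-a')^2\le C_1N^{-1/4}$.
\end{enumerate}
Then $\|\Phi_a-\Phi_{a'}\|\le CN^{-1/64}\min(\|\Phi_a\|,\|\Phi_{a'}\|)$, where $C$ depends on $c_0,C_1$.
\end{lemma}
\begin{proof}
Let $\eps=N^{-1/16}$, and let $Y,Y'$ be the parts of the two polynomials supported in $\widehat B_j$. Let $\mathcal U$ be a Borel set of polynomials that is increasing for the pointwise order on $[0,\infty)$. We claim that
\begin{equation}\label{eq:incr}
|\P(Y\in\mathcal U)-\P(Y'\in\mathcal U)|\le C\eps.
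\end{equation}
We may assume that $N$ is large. Use the coupling (ii) on $B_j$ and the same coefficients elsewhere.

Let $\rho=C_2\eps/\sqrt N$. For each aligned $k\in B_{j-1}\cup B_{j+1}$ with $a_k\le0$, independently with probability $\rho$, resample $a_k$ from its law conditioned on $a_k\ge c_0\one$. Call the resulting polynomial $Y^*$. Each modified law has density $1+O(\rho)$ with respect to the original one. So the $\chi^2$-divergence of $Y^*$ from $Y$ is $O(N\rho^2)$, and their total variation distance is $O(\eps)$.

If $C_2$ is large, Chebyshev's inequality shows that with probability $1-O(\eps)$ at least $2\eps\sqrt N/c_0$ coefficients are resampled in each of the two blocks. In that case $Y^*\ge Y+\eps E_j\one$, by using $B_{j-1}$ for $x\le1$ and $B_{j+1}$ for $x\ge1$. By (ii), $Y'\le Y+\eps E_j\one$ with probability $1-O(\eps)$. Thus $\P(Y'\in\mathcal U)\le\P(Y^*\in\mathcal U)+C\eps$, and \eqref{eq:incr} follows by symmetry.

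Now fix $\psi$. Let $X$ be the part of the polynomial outside $\widehat B_j$, and let
\[
U=\inf\{t\ge0:X+\psi+t\widehat E_j\one>0\on W\}.
\]
If $X+\psi+Y>0$ on $W$, then $\widehat Z_j(Y)\ge U$, and likewise for $Y'$. By \eqref{eq:incr} and Chebyshev's inequality, the two probabilities of positivity given $X$ differ by at most $C\min(\eps,U^{-2})$. For $t\ge1$, \eqref{eq:local} and \eqref{eq:delete} give
\[
\P(U<t)\le Cp_n(W)^d\|\Phi_a\|w(\psi)t^{3/2}.
\]
Consequently
\[
\E\min(\eps,U^{-2})=\int_{\eps^{-1/2}}^\infty2t^{-3}\P(U<t)\,dt\le C\eps^{1/4}p_n(W)^d\|\Phi_a\|w(\psi).
\]
The same bound holds with $\|\Phi_{a'}\|$.
\end{proof}

With only two moments, the large values of $\xi$ need not admit a coupling as good as (ii). We will treat them by Lindeberg's method, for which we need the following smoothness estimate.

\begin{lemma}\label{lem:smooth}
Let $0<j<2L$ and $N=N_j\ge32$. Suppose that $a_i=\frac12\g_i\theta_i+\tilde a_i$ for $i\in\widehat B_j$, where the $\g_i$ are standard Gaussians independent of each other and of everything else. For $k\in B_j$ and any $\psi$, the function
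\[
\phi(y)=\Phi_a(\psi+y\sqrt N\theta_kx^k)
\]
and its first three derivatives are bounded on $[-2,2]$ by $C\|\Phi_a\|w(\psi)$.
\end{lemma}
\begin{proof}
For a real vector $h$ supported in $\widehat B_j$ write $\hat h=\sum_ih_i\theta_ix^i$. Suppose $|h|=1/2$, and let $\mathcal A$ be the event defining $\Phi_a(\psi)$. With $X=2\la h,\g\ra$ we have
\[
\Phi_a(\psi+y\hat h)=p_n(W)^{-d}\,\E[e^{yX-y^2/2};\mathcal A].
\]
The first four derivatives of $e^{yX-y^2/2}$ at $y=0$ are bounded by $C\cosh X$. So those of the left side are bounded by $C(\Phi_a(\psi+\hat h)+\Phi_a(\psi-\hat h))$. By \eqref{eq:local} and scaling, for all $h$ and $\psi$,
\begin{equation}\label{eq:deriv}
\Big|\frac{d^m}{dy^m}\Phi_a(\psi+y\hat h)\Big|_{y=0}\le C|h|^m\|\Phi_a\|w(\psi),\qquad m\le4.
\end{equation}

The direction $\sqrt N\theta_kx^k$ has $|h|=\sqrt N$, so we approximate it by averages. Let $\ell_0=N/32$. For $\ell\in\{\ell_0,\ell_0/2,\dots,1,0\}$ put
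\[
D_\ell(x)=\frac1{2\ell+1}\sum_{|i|\le\ell}x^{2i},\qquad V_\ell(x)=\sqrt Nx^k\big(1-(1-D_\ell(x))^4\big).
\]
Then $V_0=\sqrt Nx^k$. Also $V_\ell\theta_k=\hat h$ for some $h$ supported in $\widehat B_j$ with $|h|\le15\sqrt{N/(2\ell+1)}$. For $x=e^u$,
\[
0\le D_\ell(x)-1\le\cosh(2\ell u)-1\le(\ell/\ell_0)^2e^{2\ell_0|u|}.
\]
Let $H=N^{-1/2}\sum_ix^i$, summed over aligned $i\in\widehat B_j$. At least $N/8$ of these indices are at most $k-N/4$, and at least $N/8$ are at least $k+N/4$. Hence
\[
|V_\ell-V_0|\le(\ell/\ell_0)^8\sqrt N\max(x^{k-N/4},x^{k+N/4})\le C(\ell/N)^8H.
\]
Moreover $H\one=\hat h$ with $|h|\le C$. In particular $H$ and all $|V_\ell|$ are at most $Ce_j$.

Let $\phi_\ell(y)=\Phi_a(\psi+yV_\ell\theta_k)$ and $\mathcal M=\|\Phi_a\|w(\psi)$. On $[-2,2]$ we obtain
\[
|\phi_\ell-\phi|\le C(\ell/N)^8\mathcal M,\qquad|\phi_\ell^{(m)}|\le C\Big(\frac N{\ell+1}\Big)^{m/2}\mathcal M\quad(m\le4).
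\]
The first bound uses monotonicity of $\Phi_a$ and \eqref{eq:deriv} with $m=1$ in the direction $H\one$. The second uses \eqref{eq:deriv} in the direction $V_\ell\theta_k$.

Let $\ell>\ell'$ be consecutive values, and put $z=\ell/N$ and $\varphi=\phi_{\ell'}-\phi_\ell$. Taylor's theorem gives the interpolation inequality
\[
\|\varphi^{(m)}\|_\infty\le C\big(t^{-m}\|\varphi\|_\infty+t^{4-m}\|\varphi^{(4)}\|_\infty\big),\qquad0<t\le1,
\]
on $[-2,2]$. With $t=z^{5/2}$ it yields $\|\varphi^{(m)}\|_\infty\le Cz^{1/2}\mathcal M$ for $m\le3$. Sum over $\ell$ and add the bound for $\phi_{\ell_0}$.
\end{proof}

We also use the following case of a theorem of Sakhanenko \cite{Sak}. Centered i.i.d.\ variables $X_1,\dots,X_m$ can be coupled with centered i.i.d.\ Gaussians $Y_1,\dots,Y_m$ of the same variance so that, with $C$ absolute,
\begin{equation}\label{eq:sak}
\E\max_{l\le m}\Big|\sum_{i\le l}(X_i-Y_i)\Big|^4\le Cm\,\E X_1^4.
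\end{equation}

For $N$ a power of $2$ define
\[
\sigma(N)^2=\E[\xi^2;|\xi|\le N^{1/4}],\qquad s(N)^2=\E[\xi^2;|\xi|\le N^{1/2}].
\]
For $k\in B_j$ and $N=N_j$ let
\[
J_k=\xi_k\one\{|\xi_k|>N^{1/4}\}-\mu,\qquad\mu=\E[\xi;|\xi|>N^{1/4}],
\]
so that $|\mu|\le N^{-1/4}$. Fix $r_0\ge5$ with $\sigma(2^{r_0})\ge1/2$. For $r_0\le r<L$ we transform the model $(\xi_k\theta_k)$ in three stages. Throughout, $k\in B_j$, $N=N_j$, and all Gaussians are standard and independent.
\begin{enumerate}
\item For $r\le j\le2L-r$, replace $\xi_k\theta_k$ by $(\sigma(N)\g_k+J_k)\theta_k$.
\item For $r<j<2L-r$, replace this by $s(N)\g_k\theta_k$.
\item For $r<j<2L-r$, replace this by $s(N)$ times a standard Gaussian vector in $\R^d$.
\end{enumerate}
Call the resulting model $a^{(r)}$. Let $b$ be the polynomial formed by its first $K$ and last $K$ coefficients, where $K=2^{r+1}-1$. Given $b$, the $d$ coordinates of the polynomial are independent Gaussian polynomials.

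Let $\zeta$ and $\zeta'$ be the largest norms among the first $K$ and the last $K$ coefficients. They are independent and square integrable, with laws not depending on $n$. We claim that
\begin{equation}\label{eq:dominate}
\P\Big(\sum_ka^{(r)}_kx^k+\psi>0\on W\,\Big|\,b\Big)\le C_r(1+\zeta)^{3/2}(1+\zeta')^{3/2}w(\psi)p_n(W)^d.
\end{equation}
To see this, add independent standard Gaussian vectors at the $2K$ end positions. They are all positive with probability $2^{-2Kd}$. Now apply Lemma \ref{lem:weighted} to each coordinate, with $\sum t_je_j\ge|b+\psi|$, and bound $w(b)$ by Lemma \ref{lem:scales}. In particular $\|\Phi_{a^{(r)}}\|\le C_r$.

\begin{prop}\label{prop:univ}
There are $\delta_r\to0$ such that for all $r\ge r_0$, all $n$ with $L>r$, and all intervals $W$,
\[
\|\Phi_\xi\|\le C\qquad\text{and}\qquad\|\Phi_\xi-\Phi_{a^{(r)}}\|\le\delta_r.
\]
\end{prop}
\begin{proof}
Say that a change from $a$ to $a'$ has \emph{cost} $\eps$ if $\|\Phi_a-\Phi_{a'}\|\le\eps\min(\|\Phi_a\|,\|\Phi_{a'}\|)$. We split the three stages into changes of total cost at most $\delta'_r$, where $\delta'_r<\infty$ and $\delta'_r\to0$. All norms along the way are then within a factor $e^{\delta'_r}$ of each other. Taking $r=r_0$ and using \eqref{eq:dominate} gives $\|\Phi_\xi\|\le C$. For general $r$ we then get $\|\Phi_\xi-\Phi_{a^{(r)}}\|\le C\delta'_re^{\delta'_r}$.

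Every law that occurs satisfies condition (i) of Lemma \ref{lem:couple} with a fixed $c_0$. Indeed, $\xi$ takes both signs, and each of the other laws has an independent Gaussian summand with variance at least $1/4$ and a remainder with bounded second moment.

\emph{Stage 1.} We change one block at a time. Let $\xi_k^\circ=\xi_k$ if $|\xi_k|\le N^{1/4}$. Otherwise let $\xi^\circ_k$ be a fresh sample of $\xi$ conditioned on $|\xi|\le N^{1/4}$. Then $\xi_k^\circ$ is independent of $J_k$. The variable $\xi_k-J_k-(\xi_k^\circ-\E\xi_k^\circ)$ is the centered version of $-\xi_k^\circ\one\{|\xi_k|>N^{1/4}\}$, so its variance is $O(N^{-1/2})$. Moreover
\[
\E(\xi_k^\circ-\E\xi_k^\circ)^4\le CN^{1/2},\qquad\operatorname{Var}\xi_k^\circ=\sigma(N)^2+O(N^{-1/2}).
\]
Apply \eqref{eq:sak} to $\xi_k^\circ-\E\xi_k^\circ$, independently of the $J_k$. Do this separately for even and odd $k$, so that $\theta_k$ is constant in each application. After rescaling the Gaussians to have variance $\sigma(N)^2$, we have $\E Z_j(a-a')^2\le CN^{-1/4}$. By Lemma \ref{lem:couple} the block costs $CN^{-1/64}$.

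\emph{Stage 2.} We change one coefficient at a time, replacing $J_k$ by $\rho\g'_k$, where $\rho^2=s(N)^2-\sigma(N)^2$. Let $a^-$ be the model whose $k$th coefficient is $\sigma(N)\g_k\theta_k$. The proof of \eqref{eq:delete} gives $\|\Phi_{a^-}\|\le C\min(\|\Phi_a\|,\|\Phi_{a'}\|)$. Lemma \ref{lem:smooth} applies to $a^-$. With $\phi$ as in that lemma,
\[
\Phi_a(\psi)=\E\phi(J_k/\sqrt N),\qquad\Phi_{a'}(\psi)=\E\phi(\rho\g_k'/\sqrt N).
\]
Let $\mathcal M=\|\Phi_{a^-}\|w(\psi)$. By \eqref{eq:local}, $\phi(y)\le C\mathcal M(1+|y|)^{3/2}$ for all $y$. Combining this with Lemma \ref{lem:smooth}, for all real $y$ we have
\begin{align*}
|\phi(y)-\phi(0)-\phi'(0)y-\tfrac12\phi''(0)y^2|&\le C\mathcal M|y|^3,\\
|\phi(y)-\phi(0)-\phi'(0)y|&\le C\mathcal M|y|^{3/2}.
\end{align*}
Use the first bound for the Gaussian and on $\{|\xi_k|\le\sqrt N\}$. Use the second on $\{|\xi_k|>\sqrt N\}$. The linear terms have mean zero, and $\E[J_k^2;|\xi_k|\le\sqrt N]=\rho^2+O(N^{-1/2})$. Summing over $k\in B_j$, the block costs at most
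\[
C\Big(N^{-1/2}+N^{-1/2}\E\big[|\xi|^3;|\xi|\le\sqrt N\big]+N^{1/4}\E\big[|\xi|^{3/2};|\xi|>\sqrt N\big]\Big).
\]
This is summable over powers of $2$, because for dyadic $N$
\[
\sum_{N\ge\xi^2}N^{-1/2}|\xi|^3+\sum_{N<\xi^2}N^{1/4}|\xi|^{3/2}\le C\xi^2.
\]

\emph{Stage 3.} Nothing changes if $d=1$. If $d=2$, then $\g_k\theta_k+\g_{k+1}\theta_{k+1}$ has covariance $2\,\mathrm{Id}$. Divide $B_j$ into consecutive pairs, with at most one index left over, and couple the two models so that their sums over each pair agree. Then $\sqrt N Z_j(a-a')$ is at most a constant times the largest modulus among $O(N)$ standard Gaussians. So $\E Z_j(a-a')^2\le C(\log N)/N$, and the block costs $CN^{-1/64}$.

In each stage, each dyadic $N\ge2^r$ occurs for at most two blocks. The total cost is thus bounded by the tail of a convergent series.
\end{proof}

\section{The limits exist and are positive}\label{sec:proof}

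A polynomial without roots on an interval has constant sign there. Summing over the $2^d$ choices of signs, we get
\begin{equation}\label{eq:signs}
p_n(W)^d\sum_\omega\Phi_\xi(0)=
\begin{cases}
\P(R_n\cap W=\emptyset),&d=1,\\
\P(R_n\cap(W\cup-W)=\emptyset),&d=2.
\end{cases}
\end{equation}
So it remains to understand $\Phi_\xi(0)$.

\begin{lemma}\label{lem:limit}
If $W=[1-M/n,1+M/n]$ with $M\to\infty$ and $M/n\to0$, then $\Phi_\xi(0)\to1$. If $W=I$ is as in Theorem \ref{th:main}(b), then $\Phi_\xi(0)$ has a finite limit, taken along even $n$ when $d=2$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:univ} it suffices to prove both statements for $\Phi_{a^{(r)}}(0)$ with $r$ fixed. When $d=2$, treat the two parities of $n$ separately. Then the law of the $2K$ end coefficients does not depend on $n$, and we condition on them.

Divide the polynomial by $x^K$. Its $d$ coordinates are independent, and each has the form $G+\psi_{n-2K}$ of Lemma \ref{lem:ends}, with degree $n-2K$. If $0\in W$, the condition at $0$ involves only the constant coefficient, which has been fixed. In both cases $p_{n-2K}(W)\sim p_n(W)$ by Lemma \ref{lem:gauss}, and in the second case $n^{3/8}p_n(I)$ has a positive limit.

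By Lemma \ref{lem:ends}, the conditional probability of positivity divided by $p_n(W)^d$ tends to $1$ in the first case and to a finite limit in the second. Dominated convergence, justified by \eqref{eq:dominate}, completes the proof.
\end{proof}

To rule out a zero limit in the second case, we start from a narrow window and attach suitable coefficients at both ends.

\begin{lemma}\label{lem:lower}
For large $n$ we have $\P(f_n>0\on[0,\infty))\ge cn^{-3/8}$. For large even $n$ we have $\P(f_n>0\on\R)\ge cn^{-3/4}$.
\end{lemma}
\begin{proof}
We prove the second bound. The first follows by taking $d=1$ and $x\ge0$ throughout.

Let $d=2$ and $\omega_1=\omega_2=1$. There is a fixed $\eps\in(0,1/2)$ such that, for $W=[1-\eps,1+\eps]$, we have $\Phi_\xi(0)\ge1/2$ for all large $n$. Otherwise a diagonal sequence would contradict Lemma \ref{lem:limit}. Let $\mathcal A=\{f_n>0\on W\cup-W\}$. Conditioning on $\xi_k$ and using \eqref{eq:local}, \eqref{eq:delete} and Proposition \ref{prop:univ}, we get for $t\ge1$
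\[
\P(\mathcal A,\ |\xi_k|>t)\le Cp_n(W)^2\,\E[(1+|\xi|)^{3/2};|\xi|>t]\le Cp_n(W)^2t^{-1/2}.
\]
Take $t=R(1+\min(k,n-k))^4$ with $R$ large, and sum over $k$. With probability at least $p_n(W)^2/4\ge cn^{-3/4}$, the event $\mathcal A$ holds and no coefficient exceeds its threshold. In that case, for a constant $R'$,
\begin{equation}\label{eq:outside}
|f_n(x)|\le R'\max(1,|x|)^n\qquad\text{whenever }|x|\notin W.
\end{equation}

Choose $\alpha>0$ and $-\beta<0$ in the support of $\xi$. Fix an even $m\ge2+\beta/\alpha$ with $R'(1+\eps)^{-m}\le\alpha/8$. The polynomial
\[
u_0(x)=\alpha(1+x+\dots+x^{m-2})-\beta x^{m-1}
\]
is at least $\alpha$ on $[0,1]$ and at least $\alpha/2$ on $[-1,0]$. Let $u,v$ be independent copies of $f_{m-1}$, independent of $f_n$. For some $\eta>0$, with a positive probability not depending on $n$, their coefficients are so close to those of $u_0$ that $u,v\ge\alpha/4$ on $[-1-\eta,1+\eta]$. The polynomial
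\[
u(x)+x^mf_n(x)+x^{n+2m}v(1/x)
\]
has the law of $f_{n+2m}$. We show that it is positive on the events just described.

Let $|x|\le1$. The first term is at least $\alpha/4$. The second is at least $-\alpha/8$, by $\mathcal A$ and \eqref{eq:outside}. The third is positive for $|x|\ge(1+\eta)^{-1}$, and tends to $0$ uniformly for smaller $|x|$. So the sum is positive for large $n$. Reversal gives the same conclusion for $|x|\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Lemma \ref{lem:gauss} shows that $\kappa$ exists and that $p_n(W)\sim\frac\kappa2M^{-3/8}$ for the windows in (a). Part (a) now follows from \eqref{eq:signs} and Lemma \ref{lem:limit}. For (b), $n^{3/8}p_n(I)$ converges by Lemma \ref{lem:gauss}, so \eqref{eq:signs} and Lemma \ref{lem:limit} give finite limits $c_1$ and $c_2$. They are positive by Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
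By Theorem \ref{th:main}(a) there are $M_0$ and $\eps_0>0$ such that the estimate holds for $M_0\le M\le\eps_0n$. For large $n$, the other values of $M$ follow from monotonicity in $M$ and Lemma \ref{lem:lower}. For bounded $n$ it is enough that all coefficients are positive with positive probability.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} F.~Aurzada and S.~Dereich. Universality of the asymptotics of the one-sided exit problem for integrated processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 49, 2013.

\bibitem{CNYZ} N.~A. Cook, H.~H. Nguyen, O.~Yakir, and O.~Zeitouni. Universality of Poisson limits for moduli of roots of Kac polynomials. arXiv:2105.08592.

\bibitem{DPSZ} A.~Dembo, B.~Poonen, Q.-M. Shao, and O.~Zeitouni. Random polynomials having few or no real zeros. \emph{J. Amer. Math. Soc.}, 15:857--892, 2002.

\bibitem{FFM} N.~Feldheim, O.~Feldheim, and S.~Mukherjee. Persistence and ball exponents for Gaussian stationary processes. arXiv:2112.04820.

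\bibitem{FTZ} W.~FitzGerald, R.~Tribe, and O.~Zaboronski. Asymptotic expansions for a class of Fredholm Pfaffians and interacting particle systems. \emph{Ann. Probab.}, 50, 2022. arXiv:2107.14504.

\bibitem{GM} P.~Ghosal and S.~Mukherjee. Universality of persistence of random polynomials. arXiv:2410.20714.

\bibitem{IM} I.~A. Ibragimov and N.~B. Maslova. On the expected number of real zeros of random polynomials I. Coefficients with zero means. \emph{Theory Probab. Appl.}, 16, 1971.

\bibitem{Kac} M.~Kac. On the average number of real roots of a random algebraic equation. \emph{Bull. Amer. Math. Soc.}, 49:314--320, 1943.

\bibitem{Maj} P.~Major. An improvement of Strassen's invariance principle. \emph{Ann. Probab.}, 7:55--61, 1979.

\bibitem{MatS} S.~Matsumoto and T.~Shirai. Correlation functions for zeros of a Gaussian power series and Pfaffians. \emph{Electron. J. Probab.}, 18, 2013.

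\bibitem{Mic} M.~Michelen. Real roots near the unit circle of random polynomials. \emph{Trans. Amer. Math. Soc.}, 374, 2021.

\bibitem{MS} M.~Michelen and J.~Sahasrabudhe. Random polynomials: the closest roots to the unit circle. Preprint, 2020.

\bibitem{MY} M.~Michelen and O.~Yakir. A simple proof of local universality for roots of Kac polynomials. arXiv:2511.21455.

\bibitem{NN} H.~H. Nguyen and O.~Nguyen. Hole radii for the Kac polynomials and derivatives. arXiv:2308.11515.

\bibitem{PS} M.~Poplavskyi and G.~Schehr. Exact persistence exponent for the 2D-diffusion equation and related Kac polynomials. \emph{Phys. Rev. Lett.}, 121:150601, 2018.

\bibitem{Pre} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem{Sak} A.~I. Sakhanenko. Estimates in an invariance principle. \emph{Trudy Inst. Mat. (Novosibirsk)}, 5:27--44, 1985.

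\bibitem{SV} L.~A. Shepp and R.~J. Vanderbei. The complex zeros of random polynomials. \emph{Trans. Amer. Math. Soc.}, 347:4365--4384, 1995.

\bibitem{Tal} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 6:587--600, 1996.

\end{thebibliography}

\end{document}
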